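\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Nematic order in a continuum fluid]{Nematic order in a continuum fluid with finite range Onsager interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a fluid of particles in $\bb R^3$, each carrying a freely rotating axis. The particles repel each other through a Kac pair potential of finite range, whose dependence on the two axes is that of Onsager's theory, or of the Maier--Saupe theory, or belongs to a class containing both. Mean field theory predicts a transition from an isotropic to a nematic phase at a critical activity. We prove that, at every activity above this value, the rotation symmetry is spontaneously broken as soon as the range is large enough, and that the local distribution of the axes is close to a mean field minimizer with a fixed director. We also prove that all the anisotropic minimizers of Onsager's functional are uniaxial and prolate. Earlier proofs of nematic order require either finitely many orientations or a reflection positive lattice interaction. Our proof has two main steps. First, we coarse grain the fluid and reduce it to effective models of plane rotators, with random and possibly degenerate couplings. Next, we apply reflection positivity, in a duplicated system, to the effective models. A multiscale construction shows that the resulting estimates are needed only where the couplings are under control.
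\end{abstract}

\maketitle

\section{Introduction and description of the model}
\label{sec:1}

When a fluid of elongated molecules is compressed or cooled, it can enter a nematic phase: the centers of the molecules remain disordered, while their axes line up with a spontaneously chosen direction. The theories of Onsager \cite{O} and of Maier and Saupe \cite{MS} explain this by means of a mean field functional for the distribution of the axes. For systems with finite range forces, the rigorous results are of two kinds. If the molecules have finitely many orientations, order can be proved by contour methods, both on the lattice and in the continuum \cite{BKL,DG,DGJ,JL}. The broken symmetry is then discrete. If the axes range over the whole sphere, the known proofs \cite{AZ,BC,CC} use the infrared bounds of \cite{FSS}, and therefore reflection positivity (RP) with respect to lattice planes. They require the molecules to sit on a lattice and to interact through special couplings.

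Little is known about continuous symmetry breaking when the positions are irregular. For planar spins, whose symmetry group is abelian, correlation inequalities give long range order on several random graphs \cite{DaG,DM,GS}. Balaban's renormalization group, see \cite{Bal} and its sequels, treats non abelian symmetries, but it was developed for lattice vector models. To the best of our knowledge, nematic order has not been proved for any fluid in $\bb R^3$ with a finite range pair potential and freely rotating axes.

Here we give such a proof. In its use of coarse graining, it resembles a scheme introduced by Butt\`a, Esposito, Giuliani and Marra \cite{BEGM} for a one dimensional variational problem with competing Kac interactions. Their functional is not reflection positive. They coarse grain it, by means of good and bad blocks adapted to the configuration, and apply RP to the effective functional so obtained. In our case the effective models describe plane rotators, and the reflection acts on a duplicated system rather than on physical space.

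Let us define the model. A particle is a pair $(x,\omega)\in\bb R^3\times S^2$, and $\rmd\omega$ is the uniform probability measure on $S^2$. We consider the grand canonical ensemble with activity $\lambda/\eps$ and Boltzmann factor $\rme^{-H}$, where
\begin{equation}
\label{H}
H=\eps\sum_{i<j}\varphi(x_i-x_j)\,g(\omega_i\cdot\omega_j)\;.
\end{equation}
The parameter $\eps\in(0,1]$ is small but fixed. If lengths are multiplied by $\eps^{-1/3}$, this is a fluid of activity $\lambda$ with a Kac potential of range $\eps^{-1/3}$, as in \cite{LP}. We assume that $\varphi=\psi*\psi$, where $\psi\ge0$ is continuous, radial, supported in the ball of radius $\frac12$ and of integral one; this convolution form is borrowed from \cite{LMP}. We also assume that
\begin{equation}
\label{g}
g(t)=c_0+\sum_{k\ge1}c_k(1-t^{2k})\;,\qquad c_k\ge0\;,\quad c_1>0\;,\quad \sum_kc_k<\infty\;.
\end{equation}
The inverse temperature is included in $g$. The main examples are Onsager's kernel $g=|\omega\times\omega'|=\sqrt{1-t^2}$ and the Maier--Saupe kernel $g=c_0+c_1(1-t^2)$. The Hamiltonian is invariant under the reversal of any single $\omega_i$, and under a common rotation of all of them.

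Gibbs states are defined by the DLR equations, see e.g.\ \cite{Der}. Since the potential is nonnegative, the $k$-point correlation functions are bounded by $(\lambda/\eps)^k$, in any volume and with any boundary condition. We call this Ruelle's bound. If $\lambda\|g\|_\infty<1/\rme$, the Gibbs state is unique \cite[Chapter 4]{R}, and hence isotropic.

\section{Main results and strategy of the proof}
\label{sec:2}

We first discuss the mean field problem, which identifies the relevant values of $\lambda$. The grand canonical Onsager functional is
\begin{equation}
\label{F}
F(f)=\int\!\rmd\omega\, f\Big(\log\frac f\lambda-1\Big)+\frac12G(f,f)\;,\quad G(f,f')=\iint\!\rmd\omega\,\rmd\omega'\,g(\omega\cdot\omega')f(\omega)f'(\omega')\;.
\end{equation}
We regard it as a function on the finite positive measures on $S^2$, equal to $+\infty$ on those without a density. We denote by $d$ the bounded Lipschitz distance, which metrizes weak convergence. The sublevel sets of $F$ are compact. Thus the set $\mc M_\lambda$ of its minimizers is nonempty and compact.

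For the Maier--Saupe kernel all the critical points are axially symmetric \cite{FS,LZZ}. For Onsager's kernel this is false \cite{Ball}. The bifurcations from the isotropic solution are studied in \cite{KR,V}, but we know of no earlier determination of the symmetry of the global minimizers. We need this information, and it is our first result. Let $P_2(t)=\frac12(3t^2-1)$.

\begin{theorem}
\label{thm:mf}
There exists $\lambda_c\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item If $\lambda<\lambda_c$, then $F$ has a unique minimizer, which is constant.
\item If $\lambda>\lambda_c$, then every $f\in\mc M_\lambda$ is a non constant function of $n\cdot\omega$, for a unit vector $n$ which is unique up to sign, and
\[
s(f):=\int\!\rmd\omega\,P_2(n\cdot\omega)f(\omega)>0\;.
\]
\item The order parameter $s_\lambda:=\min_{f\in\mc M_\lambda}s(f)$ satisfies $\liminf_{\lambda\downarrow\lambda_c}s_\lambda>0$.
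\end{enumerate}
\end{theorem}

We call $n$ the director of $f$, and we denote by $\mc M^e_\lambda$ the set of minimizers with director $e=(1,0,0)$. The local distribution of the axes in the particle system is the random measure on $S^2$
\[
X_x=\eps\sum_i\psi(x-x_i)\,\delta_{\omega_i}\;,\qquad x\in\bb R^3\;.
\]
Our main result is the following.

\begin{theorem}
\label{thm:main}
Given $\lambda\ne\lambda_c$ and $\delta\in(0,1)$, there exists $\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$.
\begin{enumerate}
\item If $\lambda>\lambda_c$, there is a translation invariant Gibbs state $\mu$ such that
\begin{equation}
\label{main}
\mu\big(d(X_x,\mc M^e_\lambda)\ge\delta\big)\le\delta\qquad\text{for all }x\in\bb R^3\;.
\end{equation}
\item If $\lambda<\lambda_c$, every translation invariant Gibbs state $\mu$ satisfies\\ $\mu\big(d(X_x,\mc M_\lambda)\ge\delta\big)\le\delta$ for all $x\in\bb R^3$.
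\end{enumerate}
\end{theorem}

\begin{remark}\rm
Item (2) is a routine large deviation estimate. We include it to show that $\lambda_c$ cannot be lowered in item (1). The content of item (1) is that the director is the same throughout the infinite system, at a fixed value of the range.
\end{remark}

\begin{corollary}
\label{cor}
If $\lambda>\lambda_c$ and $\eps$ is small enough, there is a translation invariant Gibbs state $\mu$ such that, for all $x,y\in\bb R^3$,
\[
\mu\Big(\int\! X_x(\rmd\omega)\,P_2(e\cdot\omega)\Big)\ge\frac{s_\lambda}2\;,\qquad
\mu\Big(\iint\! X_x(\rmd\omega)X_y(\rmd\omega')\,P_2(\omega\cdot\omega')\Big)\ge\frac{s_\lambda^2}2\;.
\]
In particular, $\mu$ has nematic long range order, and by rotating the axes one obtains a continuum of distinct Gibbs states.
\end{corollary}

Let us describe the proof. Fix a plane containing $e$, and condition on the positions and on the lengths of the projections of the axes on that plane. By Eq.\eqref{g}, the remaining angles form a ferromagnetic system of plane rotators. A conditioning of this type is well known for the Heisenberg model, see e.g.\ \cite{AGS,GdM}. We add to the rotators a set of block variables, which are strongly coupled to each other wherever the local director is close to $e$. For this effective model RP gives an estimate similar to a chessboard estimate: if $k$ blocks are tied to the boundary by disjoint three dimensional networks of strong couplings, the probability that all of them are tilted away from $e$ is exponentially small in $k$.

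This seems circular, because the couplings are known to be strong only where the system is already ordered. The way out is to estimate only the bad blocks which can be reached from the boundary through good blocks. We prove, by a purely geometric argument, that if these \emph{exposed} bad blocks are rare then all bad blocks are rare. This is Proposition \ref{prop:geo} below.

\medskip
Section \ref{sec:3} describes the coarse graining and states the finite volume estimate, Proposition \ref{prop:0}. Section \ref{sec:4} deduces Theorem \ref{thm:main} and Corollary \ref{cor} from it. Proposition \ref{prop:0} is proved in Section \ref{sec:5}, and Section \ref{sec:6} lists what remains open. The appendices contain the proofs of Theorem \ref{thm:mf}, of two local estimates, and of Proposition \ref{prop:geo}.

\section{The coarse graining procedure}
\label{sec:3}

In this section $\lambda>\lambda_c$ and $\delta\in(0,1)$ are fixed, unless otherwise stated. The purpose of the construction is the following estimate.

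\begin{proposition}
\label{prop:0}
If $\eps$ is small enough, there are arbitrarily large cubes $\Lambda$, and boundary conditions outside them, whose Gibbs measures $\mu_\Lambda$ satisfy
\[
\frac1{|\Lambda|}\int_\Lambda\!\rmd x\,\mu_\Lambda\big(d(X_x,\mc M^e_\lambda)\ge\delta\big)\le3\delta\;.
\]
\end{proposition}

\subsection{Choosing the boxes and the cells}
For a measure $m$ on $S^2$ and $a\in\{2,3\}$, let
\[
q_a(m)=\int\! m(\rmd\omega)\,(\omega^1+\rmi\omega^a)^2\;,
\]
where the superscripts $1,a$ denote components. If $f\in\mc M_\lambda$ has director $n$, the traceless part of $\int\rmd\omega\,f\,\omega\otimes\omega$ is $s(f)(n\otimes n-\frac13I)$. Hence $q_a(f)=s(f)(n^1+\rmi n^a)^2$. This number belongs to $\bb R_+=[0,\infty)$ for both values of $a$ only if $n=\pm e$, and in that case it is at least $s_\lambda$. By compactness, we can fix a positive $\delta_1<\min\{\delta,s_\lambda/2\}$ such that
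\begin{equation}
\label{compact}
\begin{gathered}
d(m,\mc M_\lambda)<\delta_1\quad\text{and}\quad \max_{a}\dist(q_a(m),\bb R_+)<\delta_1\\
\Longrightarrow\qquad d(m,\mc M_\lambda^e)<\delta\quad\text{and}\quad\min_a|q_a(m)|\ge s_\lambda/2\;.
\end{gathered}
\end{equation}

Given a cube $Q$ of side $R$, let $Q^\pm$ be the concentric cubes of side $R\pm2$, and define the event
\[
\mc E_Q=\Big\{\int_{Q^-}\!\rmd x\,\min\{1,d(X_x,\mc M_\lambda)\}\ge\delta_1^2\,|Q^-|\Big\}\;.
\]
It depends only on the particles in $Q$. The next lemma is proved in Appendix \ref{app:B}.

\begin{lemma}
\label{lem:ld}
For any $\lambda>0$ and $\delta_1\in(0,1)$, if $R$ is large enough, the probability of $\mc E_Q$ in the Gibbs measure on $Q$ tends to zero as $\eps\to0$, uniformly in the boundary condition.
\end{lemma}

We fix such an integer $R\ge6/\delta$ and partition $\bb R^3$ into the \emph{boxes} $Q_z=Rz+[0,R)^3$, $z\in\bb Z^3$. Each box is partitioned into $N_c=(R/\ell)^3$ cubic \emph{cells} $\Delta$ of side $\ell\le\frac14$, with $1/\ell$ an integer. Two cells \emph{touch} if their closures meet. We choose first $\ell$ and then $\eta\in(0,1)$ so small that
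\begin{equation}
\label{ell}
\min_{|x|\le4\ell}\varphi(x)\ge\frac{\varphi(0)}2\;,\qquad 10\lambda\sup_{|x-y|\le2\ell}|\psi(x)-\psi(y)|\le\frac{\delta_1}3\;,\qquad \frac{5\|\psi\|_\infty}{\ell^{3}}\,\eta\le\frac{\delta_1}3\;.
\end{equation}
None of these constants depends on $\eps$.

Let $\Lambda$ be any cube which is a union of boxes. As boundary condition we place $\lceil1/\eps\rceil$ particles in each cell outside $\Lambda$, all with $\omega=e$. This defines $\mu_\Lambda$.

\subsection{The block variables; good and bad boxes}
Let $\kappa=c_1\varphi(0)/4$. For each cell $\Delta\subset\Lambda$ and $a\in\{2,3\}$ we set
\begin{equation}
\label{Phi}
q^a_\Delta=\eps\sum_{x_i\in\Delta}(\omega_i^1+\rmi\omega_i^a)^2\;,\qquad \Phi^a_\Delta=q^a_\Delta+\sqrt{\eps/\kappa}\;\mc N^a_\Delta\;.
\end{equation}
The $\mc N^a_\Delta$ are standard Gaussian vectors of $\bb R^2=\bb C$, independent of each other and of the particles. We denote by $\bb P$ the joint law. The noise is added so that conditioning on $|\Phi^a_\Delta|$ preserves ferromagnetism, see Lemma \ref{lem:eff}.

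Let $N=\lfloor c_*/\eps\rfloor$, with $c_*>0$ to be chosen. A box $Q\subset\Lambda$ is a \emph{defect} if at least one of the following happens:
\begin{enumerate}
\item[(D1)] the event $\mc E_Q$ occurs;
\item[(D2)] a cell of $Q$ contains more than $2\lambda\ell^3/\eps$ particles, or fewer than $18N$ particles with $|\omega^1|\ge\frac12$;
\item[(D3)] $|\Phi^a_\Delta-q^a_\Delta|\ge\eta$ for some $a$ and some cell $\Delta\subset Q$.
\end{enumerate}
A cell is \emph{$a$-tilted} if $\dist(\Phi^a_\Delta,\bb R_+)\ge\eta$. A box in $\Lambda$ is \emph{bad} if it is a defect or contains an $a$-tilted cell for some $a$. Otherwise it is \emph{good}. An $a$-tilted cell in a box which is not a defect satisfies
\begin{equation}
\label{tilt}
|\Phi^a_\Delta|\ge\eta\;,\qquad |\arg\Phi^a_\Delta|\ge\eta':=\frac{\eta}{2\lambda\ell^3+\eta}\;.
\end{equation}
Here and below, the modulus of an angle is its distance from $2\pi\bb Z$. The defects are controlled by a local argument, also given in Appendix \ref{app:B}.

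\begin{lemma}
\label{lem:def}
For any $p_0>0$ there exists $c_*>0$ such that the following holds for $\eps$ small enough. For every $\Lambda$, the probability that $k$ given boxes are all defects is at most $p_0^k$.
\end{lemma}

The good boxes have the two properties that we need.

\begin{lemma}
\label{lem:good}
If $Q$ is good, then $d(X_x,\mc M^e_\lambda)<\delta$ for all $x\in Q$ outside a set of volume at most $2\delta|Q|$. Moreover, for each $a\in\{2,3\}$ there is a cell $\Delta\subset Q$ with $|\Phi^a_\Delta|\ge\eta$.
\end{lemma}

\begin{proof}
Since $\mc E_Q$ fails, $d(X_x,\mc M_\lambda)<\delta_1$ on a subset of $Q^-$ of volume at least $(1-\delta_1)|Q^-|$. This subset is nonempty, and its volume is at least $(1-2\delta)|Q|$. Let $x$ be one of its points. The cells that meet the support of $\psi(x-\cdot)$ lie in the unit ball around $x$, so their total volume is less than $5$. Let $x_\Delta$ be their centers. By Eq.\eqref{ell} and the failure of (D2) and (D3),
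\[
\Big|q_a(X_x)-\sum_\Delta\psi(x-x_\Delta)\Phi^a_\Delta\Big|\le\frac23\delta_1\;,\qquad \eta\sum_\Delta\psi(x-x_\Delta)<\frac13\delta_1\;.
\]
No cell is tilted, so $\dist(q_a(X_x),\bb R_+)<\delta_1$ and Eq.\eqref{compact} applies. If $|\Phi^a_\Delta|<\eta$ for all $\Delta\subset Q$, the same bounds would give $|q_a(X_x)|<\delta_1<s_\lambda/2$, which contradicts Eq.\eqref{compact}.
\end{proof}

\section{Proof of the main results}
\label{sec:4}

Theorem \ref{thm:mf} is independent of the rest and is proved in Appendix \ref{app:A}. Here we prove Theorem \ref{thm:main} and Corollary \ref{cor}, assuming Proposition \ref{prop:0}.

Let $\lambda>\lambda_c$, and apply Proposition \ref{prop:0} with $\delta/3$ in place of $\delta$. Translate the particles in $\Lambda$ by $-x$, with $x$ uniformly distributed in $\Lambda$, and let the side of $\Lambda$ tend to infinity at fixed $\eps$. By Ruelle's bound, a subsequence of these measures converges on all bounded local observables to a measure $\mu$, see \cite{Der}. The limit is translation invariant. It satisfies the DLR equations, because the range is finite and the boundary recedes to infinity in probability. The event $\{d(X_0,\mc M_\lambda^e)\ge\delta/3\}$ is local, so its probability under $\mu$ is at most $\delta$. This proves item (1).

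Let $\lambda<\lambda_c$ and let $\mu$ be a translation invariant Gibbs state. We apply Lemma \ref{lem:ld} with $\delta_1=\delta/2$. By translation invariance and the DLR equations, for $\eps$ small,
\[
\mu\big(\min\{1,d(X_0,\mc M_\lambda)\}\big)\le\delta_1^2+\mu(\mc E_Q)\le\delta^2\;.
\]
Markov's inequality gives item (2). \qed

\medskip
We turn to Corollary \ref{cor}. If $f,f'\in\mc M^e_\lambda$, then $\int P_2(e\cdot\omega)f\ge s_\lambda$ and $\iint P_2(\omega\cdot\omega')ff'=s(f)s(f')\ge s_\lambda^2$. By Eq.\eqref{main}, outside an event of probability at most $2\delta$ the same inequalities hold for $X_x$ and $X_y$, up to errors $O(\delta)$. By Ruelle's bound, the fourth moment of $X_x(S^2)$ is bounded uniformly in $\eps$. Hence the exceptional event contributes $O(\sqrt\delta)$ to the two expectations, and it suffices to take $\delta$ small. The first expectation vanishes in any state which is invariant under the rotations of the axes. Thus the orbit of $\mu$ under $SO(3)$ is connected and is not a single point. \qed

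\section{Proof of Proposition \ref{prop:0}}
\label{sec:5}

By Lemma \ref{lem:good}, it suffices to prove that each box in $\Lambda$ is bad with probability at most $\delta$. After a translation, we may assume that the box is $Q_0$.

We first state the geometric ingredient. Write the sites of $\bb Z^3$ as $z=(y,t)$, with $y\in\bb Z^2$, and call $t$ the time. On the lattice, $|\cdot|$ is the supremum norm. Let $\mc C_T=\{(y,t)\colon |y|\le t\le T\}$. A \emph{path} from $(y_0,t_0)\in\mc C_T$ is a sequence $\pi(t)\in\bb Z^2$, $t_0\le t\le T$, with $\pi(t_0)=y_0$ and $|\pi(t+1)-\pi(t)|\le1$. It visits the sites $(\pi(t),t)$, which belong to $\mc C_T$. A \emph{channel} from $(y_0,t_0)$ is a probability measure $\nu$ on such paths for which
\begin{equation}
\label{channel}
\sum_{t_0<t_1<\dots<t_m\le T}\nu\otimes\nu\big(\pi(t_i)=\pi'(t_i)\text{ for }i=1,\dots,m\big)\le C_0^m\qquad\text{for all }m\ge1\;.
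\end{equation}
Here $C_0$ is an absolute constant, fixed in Appendix \ref{app:C}. The \emph{trace} of a channel is the set of sites that it visits with positive probability.

Given $\mc B\subset\mc C_T$, a set $A$ is \emph{exposed} if $A\subset\mc B$ and there are channels from the points of $A$ whose traces are pairwise disjoint and meet $\mc B$ only at their starting points.

\begin{proposition}
\label{prop:geo}
For any $\delta>0$ there exists $p\in(0,1)$ with the following property. Let $T\ge1$ and let $\mc B$ be a random subset of $\mc C_T$. If
\begin{equation}
\label{exposed}
\bb P(A\text{ is exposed})\le p^{|A|}\qquad\text{for all }A\subset\mc C_T\;,
\end{equation}
then $\bb P(0\in\mc B)\le\delta$.
\end{proposition}

No independence or monotonicity is assumed here. The proof is in Appendix \ref{app:C}. We take $T$ so large that all the boxes $Q_{(y,T)}$ lie outside $\Lambda$, and we let $\mc B$ be the set of $z\in\mc C_T$ such that $Q_z$ is contained in $\Lambda$ and is bad. It remains to verify Eq.\eqref{exposed}.

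\subsection{The effective model}
By a \emph{rotator model} we mean a probability measure on a finite dimensional torus with density proportional to
\begin{equation}
\label{rot}
\exp\Big\{\sum_jJ_j\cos(m_j\cdot\theta)\Big\}\;,\qquad J_j\ge0\;,\quad\sum_jJ_j<\infty\;,
\end{equation}
where the $m_j$ are nonzero integer vectors. A \emph{submodel} is obtained by decreasing some of the $J_j$, possibly to zero. It \emph{involves} the coordinates that appear in its nonzero terms.

Fix $a\in\{2,3\}$ and let $b$ be the other index. Both $H$ and $q^a_\Delta$ are even in each $\omega_i$. We may therefore reverse $\omega_i$ whenever $\omega_i^b<0$, and then write $\omega_i^1+\rmi\omega_i^a=r_i\rme^{\rmi\theta_i}$. This gives
\begin{equation}
\label{scalar}
\omega_i\cdot\omega_j=r_ir_j\cos(\theta_i-\theta_j)+\sqrt{(1-r_i^2)(1-r_j^2)}\;.
\end{equation}
The boundary particles have $r_i=1$ and $\theta_i=0$. We set $\tau_i=2\theta_i$ and $\tau_\Delta=\arg\Phi^a_\Delta$. Let $\mc F_a$ be the $\sigma$-algebra generated by the positions, the $r_i$ and the $|\Phi^a_\Delta|$.

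\begin{lemma}
\label{lem:eff}
Conditionally on $\mc F_a$, the angles $\theta_i$, $x_i\in\Lambda$, and $\tau_\Delta$, $\Delta\subset\Lambda$, form a rotator model. It has a submodel whose terms are
\begin{equation}
\label{terms}
\begin{aligned}
&\kappa\,|\Phi^a_\Delta|\,r_i^2\cos(\tau_i-\tau_\Delta) &&\text{for } x_i\in\Delta\subset\Lambda\;,\\
&\kappa\,\eps\, r_i^2r_j^2\cos(\tau_i-\tau_j) &&\text{for $x_i,x_j$ in distinct touching cells}\;.
\end{aligned}
\end{equation}
In the second line, one of the two particles may be a boundary particle.
\end{lemma}

\begin{proof}
Under $\rmd\omega$, the angle $\theta$ is uniform and independent of $r$. By Eqs.\eqref{g} and \eqref{scalar}, $-g(\omega_i\cdot\omega_j)$ is a constant plus a power series in $\cos(\theta_i-\theta_j)$ with nonnegative summable coefficients. Every power of a cosine is a nonnegative combination of cosines of multiple angles. Hence $\rme^{-H}$ has the form \eqref{rot}. The term $k=1$ of Eq.\eqref{g} contains $\frac12c_1\eps\varphi(x_i-x_j)r_i^2r_j^2\cos(\tau_i-\tau_j)$. By Eq.\eqref{ell}, this coefficient is at least $\kappa\eps r_i^2r_j^2$ if the two particles lie in the same cell or in touching cells.

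Up to an $\mc F_a$-measurable factor, the Gaussian density $\exp\{-\kappa|\Phi^a_\Delta-q^a_\Delta|^2/2\eps\}$ equals
\[
\exp\Big\{\kappa|\Phi^a_\Delta|\sum_{x_i\in\Delta}r_i^2\cos(\tau_i-\tau_\Delta)-\kappa\eps\sum_{\substack{i<j\\ x_i,x_j\in\Delta}}r_i^2r_j^2\cos(\tau_i-\tau_j)\Big\}\;.
\]
The negative terms are absorbed by the ones just found in $-H$.
\end{proof}

\subsection{Reflection positivity and a product estimate}
Let $Z_\alpha$ and $\av{\cdot}_\alpha$ be the partition function and the expectation obtained from Eq.\eqref{rot} by replacing each $\cos(m_j\cdot\theta)$ with $\cos(m_j\cdot\theta-\alpha_j)$. The following inequality is due to Messager, Miracle-Sol\'e and Pfister \cite{MMP}, and rests on Ginibre's duplication \cite{Gi}. We recall its proof.

\begin{lemma}
\label{lem:rp}
For every integer vector $m$, $|\av{\rme^{\rmi m\cdot\theta}}_\alpha|\le\av{\cos(m\cdot\theta)}_0$. Consequently, $Z_\alpha/Z_0$ does not decrease when we pass to a submodel.
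\end{lemma}

\begin{proof}
Take a copy $\theta$ without phases and an independent copy $\theta'$ with phases. Substitute $\theta=u-v$ and $\theta'=u+v$; this map preserves the Haar measure. For any real $\beta$,
\begin{align*}
\cos(m\cdot\theta)+\cos(m\cdot\theta'-\beta)&=2\cos(m\cdot u-\beta/2)\cos(m\cdot v-\beta/2)\;,\\
\cos(m\cdot\theta)-\cos(m\cdot\theta'-\beta)&=2\sin(m\cdot u-\beta/2)\sin(m\cdot v-\beta/2)\;.
\end{align*}
By the first identity, the joint weight expands into a sum of terms $B(u)B(v)$, with $B$ real and nonnegative coefficients. It is thus reflection positive for the reflection $u\leftrightarrow v$. The second identity then gives $\av{\cos(m\cdot\theta)}_0\ge\av{\cos(m\cdot\theta-\beta)}_\alpha$, and we maximize over $\beta$. Finally,
\[
\partial_{J_j}\log(Z_\alpha/Z_0)=\av{\cos(m_j\cdot\theta-\alpha_j)}_\alpha-\av{\cos(m_j\cdot\theta)}_0\le0\;.\qedhere
\]
\end{proof}

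The next lemma takes the place of the chessboard estimate.

\begin{lemma}
\label{lem:prod}
For any $\eta',p_1\in(0,1)$ there exists $\chi<1$ with the following property. Suppose that a rotator model has $k$ submodels $\av{\cdot}_1,\dots,\av{\cdot}_k$ which involve pairwise disjoint sets of coordinates. Suppose that the $i$-th one involves a coordinate $\vartheta_i$ with $\av{\cos\vartheta_i}_i\ge\chi$. Then, in the original model, the probability that $|\vartheta_i|\ge\eta'$ for all $i$ is at most $p_1^k$.
\end{lemma}

\begin{proof}
Let $W(\vartheta)=\rme^{h(\cos\vartheta-1)}\le1$, with $h\ge4/\eta'^2$. Add the terms $h\cos(\vartheta_i-\alpha_i)$ to the exponent, and then decrease the original couplings to those of the union of the $k$ submodels. By Lemma \ref{lem:rp},
\[
\Big\langle\prod_iW(\vartheta_i-\alpha_i)\Big\rangle\le\frac{\av{\prod_iW(\vartheta_i-\alpha_i)}}{\av{\prod_iW(\vartheta_i)}}\le\prod_i\frac{\av{W(\vartheta_i-\alpha_i)}_i}{\av{W(\vartheta_i)}_i}\;.
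\]
We integrate each $\alpha_i$ over the arc $|\alpha_i|\ge\eta'/2$. If $|\vartheta|\ge\eta'$, this arc contains the arc of length $2h^{-1/2}$ centered at $\vartheta$, where $W(\vartheta-\alpha)\ge\rme^{-1/2}$. So the probability in question is at most
\[
\prod_i\Big[h^{1/2}\int_{|\alpha|\ge\eta'/2}\!\rmd\alpha\,\frac{\av{W(\vartheta_i-\alpha)}_i}{\av{W(\vartheta_i)}_i}\Big]\;.
\]
Fix $h$ so large that $2\pi h^{1/2}W(\eta'/2)\le p_1/2$. The function $W$ is Lipschitz, and $\av{|\vartheta_i|}_i\le\pi\sqrt{1-\chi}$. Hence the integrand tends to $W(\alpha)$ as $\chi\to1$, uniformly in $\alpha$ and in the submodel. For $\chi$ close to $1$, each factor is at most $p_1$.
\end{proof}

\subsection{Propagation of order along a channel}
We now construct the submodels. A \emph{link} of length $l\ge1$ and strength $c>0$ consists of two terminal angles $\tau,\tau'$ and of $l$ groups of $N$ interior angles each. Its weight is
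\[
\exp\Big\{cN\,{\rm Re}\Big(\rme^{-\rmi\tau}\sigma_1+\sum_{j=1}^{l-1}\bar\sigma_j\sigma_{j+1}+\bar\sigma_l\,\rme^{\rmi\tau'}\Big)\Big\}\;,
\]
where $\sigma_j$ is the average of $\rme^{\rmi\tau_i}$ over the $j$-th group. By integrating out the interior angles and normalizing, we get an even probability density $w(\tau-\tau')$ on the circle.

\begin{lemma}
\label{lem:link}
For fixed $c$ and $l$, $\int\rmd\tau\,w(\tau)\cos\tau\to1$ as $N\to\infty$.
\end{lemma}

\begin{proof}
By the theorems of Cram\'er and Varadhan \cite{DZ}, the law of $(\tau,\tau',\sigma)$ concentrates on the minimizers of $\sum_jI(|\sigma_j|)-c\,{\rm Re}(\cdots)$. Here $I(r)=r^2+O(r^4)$ is the rate function of the uniform measure on the unit circle. Take a minimizer. Replacing each $\sigma_j$ by $|\sigma_j|$, and $\tau,\tau'$ by $0$, does not increase the function, so it gives another minimizer. If $j$ were the first index with $\sigma_j=0$, raising this entry to a small $r>0$ would gain a term linear in $r$ at a cost $O(r^2)$. Hence all the $\sigma_j$ are nonzero. The replacement would then strictly decrease the function, unless $\tau=\arg\sigma_1=\dots=\arg\sigma_l=\tau'$.
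\end{proof}

\begin{lemma}
\label{lem:anchor}
Given $\chi<1$ and $c_*>0$, the following holds for $\eps$ small enough, uniformly in $\Lambda$ and $T$. Suppose that $Q_z\subset\Lambda$ is not a defect, and that $\Delta\subset Q_z$ satisfies $|\Phi^a_\Delta|\ge\eta$. Let $\nu$ be a channel from $z$ whose trace meets $\mc B$ at most in $z$. Then the model of Lemma \ref{lem:eff} has a submodel which involves only the particles and the cells in the boxes of the trace, and in which $\av{\cos\tau_\Delta}\ge\chi$.
\end{lemma}

\begin{proof}
We stop each path at the first site whose box is outside $\Lambda$. To every site of the stopped paths we assign a terminal angle. For $z$ it is $\tau_\Delta$. Any other box inside $\Lambda$ is good, and we take $\tau_{\Delta'}$ for a cell $\Delta'$ of that box with $|\Phi^a_{\Delta'}|\ge\eta$, which exists by Lemma \ref{lem:good}. For a box outside $\Lambda$ the terminal angle is the constant $0$.

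A \emph{step} $\mathsf s$ is a pair of consecutive sites of a stopped path. Its two boxes have at least a corner in common. If both lie in $\Lambda$, we join their terminal cells by a chain of distinct, consecutively touching cells of the two boxes. If the second box is outside $\Lambda$, the chain stays in the first box and ends at a cell which touches the second. The length of a chain is at most $2N_c$. In each cell of the chain we select $N$ particles with $|\omega^1|\ge\frac12$, and hence with $r_i\ge\frac12$. A site belongs to at most $18$ steps, and (D2) fails. So we can use different particles for different steps.

In Eq.\eqref{terms}, the coupling between a terminal $\tau_{\Delta'}$ and a selected particle of $\Delta'$ is at least $\kappa\eta/4$. The coupling between selected particles in consecutive cells is at least $\kappa\eps/16\ge\kappa c_*/(32N)$. The boundary particles of a cell act on a selected particle in a touching cell with total coupling at least $\kappa/4$. Hence there is a submodel consisting of one link for each step, all of strength $c=\kappa\min\{\eta/4,c_*/32\}$, and with disjoint interiors. Here we use that $\tau_i=2\theta_i$ is uniform when $\theta_i$ is. Let $w_{\mathsf s}$ be the densities of these links, $\chi_{\mathsf s}=\int w_{\mathsf s}\cos$, and $\chi_0=\min_{\mathsf s}\chi_{\mathsf s}$. By Lemma \ref{lem:link}, $\chi_0\to1$ as $\eps\to0$.

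We conclude with the argument of \cite{AMMSS,GS}. On an auxiliary probability space, let the non constant terminal angles be independent and uniform, and let $\zeta_{\mathsf s}$ be further independent angles with densities $w_{\mathsf s}$. For a step with initial terminal $\tau$ and final terminal $\tau'$, put $Y_{\mathsf s}=\tau-\tau'-\zeta_{\mathsf s}$. Given $Y$, the terminals have density proportional to $\prod_{\mathsf s}w_{\mathsf s}(\tau-\tau'-Y_{\mathsf s})$. This is their marginal in our submodel, with the phase $Y_{\mathsf s}$ inserted between $\tau$ and the first group of each link. By Lemma \ref{lem:rp},
\[
\big|\bb E(\rme^{\rmi\tau_\Delta}\,|\,Y)\big|\le\av{\cos\tau_\Delta}\;.
\]
The terminal angles telescope along each path, so that
\[
M:=\sum_\pi\nu(\pi)\prod_{\mathsf s\in\pi}\frac{\rme^{-\rmi Y_{\mathsf s}}}{\chi_{\mathsf s}}=\rme^{-\rmi\tau_\Delta}\sum_\pi\nu(\pi)\prod_{\mathsf s\in\pi}\frac{\rme^{\rmi\zeta_{\mathsf s}}}{\chi_{\mathsf s}}\;.
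\]
Since $M$ is a function of $Y$, we have $1=\bb E(\rme^{\rmi\tau_\Delta}M)\le\av{\cos\tau_\Delta}\,(\bb E|M|^2)^{1/2}$. Let $\mc I$ be the number of times, after the initial one, at which two independent paths coincide. It bounds the number of their common steps. With $\upsilon=\chi_0^{-2}-1$, the binomial theorem and Eq.\eqref{channel} give
\[
\bb E|M|^2=\nu\otimes\nu\Big(\prod_{\mathsf s\in\pi\cap\pi'}\chi_{\mathsf s}^{-2}\Big)\le\nu\otimes\nu\big((1+\upsilon)^{\mc I}\big)\le\sum_{m\ge0}(C_0\upsilon)^m\;.
\]
Thus $\av{\cos\tau_\Delta}\ge(1-C_0\upsilon)^{1/2}\ge\chi$ for $\eps$ small.
\end{proof}

\subsection{Proof of Eq.\eqref{exposed}}
Let $p$ be given by Proposition \ref{prop:geo}, and set $p_0=(p/6)^3$ and $p_1=p_0/N_c$. We fix $c_*$ by Lemma \ref{lem:def}, and $\chi$ by Lemma \ref{lem:prod} with $\eta'$ as in Eq.\eqref{tilt}. We then take $\eps$ so small that Lemmas \ref{lem:def} and \ref{lem:anchor} apply.

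If a nonempty set $A$ is exposed, it has a subset $A'$, with $|A'|\ge|A|/3$, of one of three types. Either all its boxes are defects, or, for $a=2$ or for $a=3$, none of them is a defect and each contains an $a$-tilted cell. For a given $A'$, the first type has probability at most $p_0^{|A'|}$.

For the other two types, fix $a$, the set $A'$, and a cell $\Delta_z\subset Q_z$ for each $z\in A'$. Suppose that $A'$ is exposed, that its boxes are not defects, and that these cells are $a$-tilted. By Eq.\eqref{tilt} and Lemma \ref{lem:anchor}, two events then occur:
\begin{itemize}
\item the model of Lemma \ref{lem:eff} has submodels, indexed by $z\in A'$, which involve disjoint sets of coordinates and satisfy $\av{\cos\tau_{\Delta_z}}\ge\chi$;
\item $|\tau_{\Delta_z}|\ge\eta'$ for all $z\in A'$.
\end{itemize}
The channels depend on the angles. However, the first event is a property of the couplings alone, and so it is determined by $\mc F_a$. On this event, Lemma \ref{lem:prod} bounds the conditional probability of the second one by $p_1^{|A'|}$. There are $N_c^{|A'|}$ choices for the cells, so each of these two types also has probability at most $p_0^{|A'|}$. Summing over the type and over $A'$,
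\[
\bb P(A\text{ is exposed})\le3\cdot2^{|A|}\,p_0^{|A|/3}\le p^{|A|}\;.
\]
Proposition \ref{prop:geo} now shows that $Q_0$ is bad with probability at most $\delta$. This completes the proof of Proposition \ref{prop:0}. \qed

\section{Conclusions}
\label{sec:6}

We proved that a three dimensional fluid with a finite range repulsive pair potential of Onsager or Maier--Saupe type breaks the rotation symmetry of its axes. The result holds at every activity above the mean field transition, provided that the range is large enough. By Theorems \ref{thm:mf} and \ref{thm:main}, the order parameter is arbitrarily small at $\lambda_c-\delta$ and bounded away from zero at $\lambda_c+\delta$, for any small $\delta$ and $\eps$ small enough. Three questions are not settled by our arguments.

\smallskip
\noindent(1) We have not proved that the transition is discontinuous at fixed $\eps$. This would require a Pirogov--Sinai theory in which one of the phases is massless.

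\smallskip
\noindent(2) Eq.\eqref{main} shows that the local density is close to that of a homogeneous minimizer. It does not exclude a positional order of very small amplitude, although none is expected.

\smallskip
\noindent(3) The potential \eqref{H} does not couple the axes to the direction of $x_i-x_j$. For hard rods this coupling is present, and Lemma \ref{lem:eff} fails. Proposition \ref{prop:geo} does not depend on the model and remains available.

\appendix

\section{Proof of Theorem \ref{thm:mf}}
\label{app:A}

A minimizer solves $f(\omega)=\lambda\exp\{-\int\rmd\omega'\,g(\omega\cdot\omega')f(\omega')\}$. It is therefore continuous, positive and at most $\lambda$. We write $f=\rho u$, with $u$ a probability density.

\subsection{Symmetry of the minimizers}
Here $\lambda>0$ is arbitrary. We use a termwise comparison with a series with positive coefficients, in the spirit of the Hardy--Littlewood majorant inequality.

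Choose any orthonormal frame, and put $\zeta=(\omega^1+\rmi\omega^2)/\sqrt2$. Then $\omega\cdot\omega'=\zeta\bar\zeta'+\bar\zeta\zeta'+\omega^3\omega'^3$. For $\alpha\in\bb N_0^3$ let $Y_\alpha=\zeta^{\alpha_1}\bar\zeta^{\alpha_2}(\omega^3)^{\alpha_3}$, and call $\alpha_1-\alpha_2$ the \emph{charge} of $\alpha$. The multinomial formula gives
\[
\sum_{k\ge1}c_k(\omega\cdot\omega')^{2k}=\sum_\alpha b_\alpha Y_\alpha(\omega)\overline{Y_\alpha(\omega')}\;,\qquad\sum_\alpha b_\alpha|Y_\alpha|^2=\sum_{k\ge1}c_k\;,
\]
with $b_\alpha\ge0$. We keep only the $\alpha$ with $b_\alpha>0$. They have even degree, they include $(2,0,0)$, and $b_\alpha$ is symmetric in $\alpha_1,\alpha_2$. The integral over $S^2$ of a product of such monomials is strictly positive if the total charge is zero, since the power of $\omega^3$ is then even. Otherwise it vanishes.

Let $m_\alpha=m_\alpha(u)=\int\bar Y_\alpha u$. Among probability densities, $u$ minimizes
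\[
\mc F(u)=\int u\log u-\frac\rho2\sum_\alpha b_\alpha|m_\alpha(u)|^2\;.
\]
Define
\[
h=\rho\sum_\alpha b_\alpha m_\alpha Y_\alpha\;,\qquad h^\sharp=\rho\sum_\alpha b_\alpha|m_\alpha|Y_\alpha\;,\qquad Z=\int\rme^h\;,\qquad Z^\sharp=\int\rme^{h^\sharp}\;.
\]
By the Cauchy--Schwarz inequality, both series converge absolutely and uniformly. Both are real, because exchanging $\alpha_1$ and $\alpha_2$ conjugates $Y_\alpha$ and $m_\alpha$. We have $u=\rme^h/Z$. Let $u^\sharp=\rme^{h^\sharp}/Z^\sharp$ and $m_\alpha^\sharp=m_\alpha(u^\sharp)$. Then
\begin{align*}
\mc F(u)&=\frac\rho2\sum_\alpha b_\alpha|m_\alpha|^2-\log Z\;,\\
\mc F(u^\sharp)&\le\rho\sum_\alpha b_\alpha\Big(|m_\alpha||m^\sharp_\alpha|-\frac12|m^\sharp_\alpha|^2\Big)-\log Z^\sharp\le\frac\rho2\sum_\alpha b_\alpha|m_\alpha|^2-\log Z^\sharp\;.
\end{align*}
By minimality, $Z^\sharp\le Z$. On the other hand, if we expand the exponentials and integrate, each term of $Z^\sharp$ is the modulus of the corresponding term of $Z$. Hence all the terms of $Z$ are nonnegative. In other words, any product of the $m_\alpha$ with total charge zero is nonnegative.

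The charges of the nonzero $m_\alpha$ form a symmetric set, so their finite sums form a subgroup $\Gamma\subset\bb Z$. By what we just proved, the phase of a product of nonzero $m_\alpha$ depends only on its total charge. This defines a character of $\Gamma$, which has the form $j\mapsto\rme^{\rmi j\vartheta}$. After a rotation of the frame about its third axis, we thus have
\begin{equation}
\label{pos}
m_\alpha\ge0\quad\text{for all }\alpha\;.
\end{equation}
In this frame $h=h^\sharp$, so $f$ is invariant under the reflection $\omega^2\to-\omega^2$.

The third axis was arbitrary. Hence every line through the origin lies in a mirror plane of $f$. Finitely many planes cannot cover $\bb R^3$, so the symmetry group of $f$ is an infinite closed subgroup of $O(3)$. It therefore contains all the rotations about some axis $n$. If $f$ is not constant, $n$ is unique up to sign, because the rotations about two distinct axes generate $SO(3)$. In that case every symmetry of $f$ maps $n$ to $\pm n$.

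Assume that $f$ is not constant. Choose the third axis at an angle $\pi/4$ from $n$, and a frame for which Eq.\eqref{pos} holds. The reflection $\omega^2\to-\omega^2$ maps $n$ to $\pm n$, so the second component of $n$ vanishes. No nontrivial rotation about the third axis maps $n$ to $\pm n$, so none of them preserves $h$. This forces $\Gamma=\bb Z$. Consequently, the expansion of $m_{(2,0,0)}=Z^{-1}\int\bar\zeta^2\rme^h$, whose terms are all nonnegative, has a strictly positive term. Since $\rho\,m_{(2,0,0)}=\frac12s(f)(n^1)^2$, we conclude that $s(f)>0$.

\subsection{The threshold}
For a probability density $u$ of finite entropy, let $G_u=G(u,u)>0$ and $\Pi_u(\lambda)=-\min_\rho F(\rho u)$. The minimum is attained at a unique $\rho_u$, and
\[
\log\frac{\rho_u}\lambda+\int u\log u+\rho_uG_u=0\;,\qquad\Pi_u=\rho_u+\frac12\rho_u^2G_u\;,\qquad\lambda\,\partial_\lambda\Pi_u=\rho_u\;.
\]
Moreover, $G_1-G_u=-G(u-1,u-1)=\sum_\alpha b_\alpha|m_\alpha(u-1)|^2\ge0$.

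Suppose that $u\ne1$ and $\Pi_u(\lambda)\ge\Pi_1(\lambda)$. Since $\int u\log u>0$, we must have $G_u<G_1$, and the formula for $\Pi_u$ gives $\rho_u>\rho_1$. So $\Pi_u-\Pi_1$ has positive derivative wherever it is nonnegative. It follows that, if there is a non constant minimizer at some $\lambda$, no constant is a minimizer at any larger activity. Let $\lambda_c$ be the infimum of the activities that admit a non constant minimizer.

Since $c_1>0$, there is a bounded $u$ with $G_u<G_1$. As $\lambda\to\infty$ we have $\Pi_u\sim(\log\lambda)^2/(2G_u)$, and similarly for $\Pi_1$, so $\lambda_c<\infty$. By Pinsker's inequality, $\int u\log u\ge\frac12\|u-1\|_1^2$, while $G_1-G_u\le\|g\|_\infty\|u-1\|_1^2$. Since $\rho\le\lambda$, this gives $\lambda_c\ge1/\|g\|_\infty$. Items (1) and (2) are proved. Note that $s(f)$ is proportional to the norm of the traceless part of $\int f\,\omega\otimes\omega$. It is thus continuous, and $s_\lambda>0$.

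Item (3) follows from the classical observation that $F$ has a cubic term, cf.\ \cite{KR}. Suppose that it fails. Then there are non constant minimizers $\rho_ju_j$, at activities $\lambda_j\downarrow\lambda_c$, with $s(\rho_ju_j)\to0$. By the Euler--Lagrange equation, a subsequence converges uniformly to a minimizer at $\lambda_c$. By the previous subsection, the limit is a constant $\rho$. Let $\mc K\ge0$ be the operator with kernel $-g$ on the functions of zero mean in $L^2(S^2)$. Since $u_j$ is proportional to $\exp\{\rho_j\mc K(u_j-1)\}$, we have $\|u_j-1\|_2\le(1+o(1))\rho_j\|\mc K\|\,\|u_j-1\|_2$. Hence $\rho\|\mc K\|\ge1$. The norm of $\mc K$ is attained at a Legendre polynomial $P=P_l(\omega^3)$ of even degree $l\ge2$, for which $\int P^3>0$. Therefore $\mc F(1+tP)-\mc F(1)\le-\frac16t^3\int P^3+O(t^4)<0$ for small $t>0$. This contradicts the minimality of $\rho$. \qed

\section{Proof of Lemmas \ref{lem:ld} and \ref{lem:def}}
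\label{app:B}

\subsection{Proof of Lemma \ref{lem:ld}}
Let $Z_Q(\mc E)$ be the grand canonical partition function in $Q$ with empty boundary condition, restricted to the event $\mc E$. The potential is nonnegative and has range one. In the numerator of the probability of $\mc E_Q$ we drop the interaction with the exterior. In the denominator we keep only the configurations contained in $Q^-$. For every boundary condition, this bounds the probability by $Z_Q(\mc E_Q)/Z_{Q^-}$.

For the Poisson process of intensity $\lambda/\eps$ on $\bar Q\times S^2$, the measure $X=\eps\sum_i\delta_{(x_i,\omega_i)}$ obeys a large deviation principle in the weak topology. The speed is $1/\eps$ and the good rate function is $\int(f\log(f/\lambda)-f+\lambda)$. This is Sanov's theorem \cite{DZ} with a Poisson number of points. We have
\[
H=\frac1{2\eps}\iint\varphi\,g\,\rmd X\,\rmd X-\frac12\varphi(0)g(1)\,X(\bar Q\times S^2)\;.
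\]
The double integral is nonnegative and continuous in $X$. The exponential of the last term has all its moments bounded uniformly in $\eps$, so by H\"older's inequality it does not affect the exponential rates. The event $\mc E_Q$ is closed. Varadhan's lemma gives
\[
\limsup_{\eps\to0}\eps\log\frac{Z_Q(\mc E_Q)}{Z_{Q^-}}\le-\inf_{\mc E_Q}F_Q+\inf F_{Q^-}\;,
\]
where, writing $f_x=f(x,\cdot)$,
\[
F_Q(f)=\int_Q\!\rmd x\int\!\rmd\omega\,f\Big(\log\frac f\lambda-1\Big)+\frac12\int_Q\!\rmd x\int_Q\!\rmd y\,\varphi(x-y)\,G(f_x,f_y)\;.
\]
Let $\Pi=-\min F>0$. A profile which is constant in $x$ gives $\inf F_{Q^-}\le-\Pi|Q^-|$. For the other term, extend $f$ by zero and convolve in $x$. The identity $\varphi=\psi*\psi$ and Jensen's inequality give
\[
F_Q(f)\ge\int_{Q^+}\!\rmd x\,F\big((\psi*f)_x\big)\;.
\]
On $\mc E_Q$, the distance of $(\psi*f)_x$ from $\mc M_\lambda$ is at least $\delta_1^2/2$ on a set of volume at least $\delta_1^2|Q^-|/2$. On this set $F+\Pi\ge c'$, with $c'>0$ independent of $R$, by the compactness of the sublevel sets. The limsup is therefore at most $\Pi(|Q^+|-|Q^-|)-c'\delta_1^2|Q^-|/2$, which is negative for $R$ large. \qed

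\subsection{Proof of Lemma \ref{lem:def}}
Fix a box $Q\subset\Lambda$. Condition on the particles outside $Q^+$ and on the Gaussian variables of the cells outside $Q$. All the following bounds are uniform in this conditioning.

The probabilities of (D1) and (D3) tend to zero with $\eps$, by Lemma \ref{lem:ld} and Eq.\eqref{Phi}. Let $n_\Delta$ be the number of particles in a cell $\Delta\subset Q^+\cap\Lambda$. Ruelle's bound gives $\bb E\,2^{n_\Delta}\le\exp(\lambda\ell^3/\eps)$. Hence the event $E$ that $n_\Delta\le2\lambda\ell^3/\eps$ for all these cells has probability tending to one.

On $E$, the energy needed to insert a particle in $Q$ is at most a constant $C_1$, independent of $\eps$ and $c_*$. Let $n'$ be the number of particles with $|\omega^1|\ge\frac12$ in a given cell of $Q$. The corresponding subset of $\bb R^3\times S^2$ has measure $\ell^3/2$. By inserting one particle in it, we get
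\[
(j+1)\,\bb P(n'=j+1)\ge\frac{\lambda\ell^3}{2\eps}\,\rme^{-C_1}\,\bb P(n'=j,\,E)\;.
\]
Summing over $j<18N$ gives $\bb P(n'<18N,\,E)\le36\,c_*\rme^{C_1}/(\lambda\ell^3)$. We may assume that $p_0<1$. If we choose first $c_*$ and then $\eps$ small, the conditional probability that $Q$ is a defect is at most $p_0^8$.

Whether a box is a defect depends only on the variables inside it. Among $k$ boxes $Q_z$, at least $k/8$ have the same value of $z$ modulo $2$. Each of these lies outside the enlargements $Q^+$ of the others. The lemma follows by successive conditioning. \qed

\section{Proof of Proposition \ref{prop:geo}}
\label{app:C}

We combine two known devices. One is the decomposition of a sparse set into isolated islands of increasing size, as in the work of G\'acs \cite{Ga}. The other is the construction of unpredictable paths from independent randomness on many scales \cite{BPP,HM}. Throughout, $C$ denotes absolute constants and $|\cdot|$ is the supremum norm. The scales are
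\[
a_{-1}=1\;,\qquad a_{k}=2^{k+9}a_{k-1}\;,\qquad L_k=2^{k+5}a_k\;,\qquad M_k=L_k^{3/2}\qquad(k\ge0)\;.
\]
Thus $a_{k+1}=32L_k$ and $M_k\ge4L_k$. Since $\log a_k$ is of order $k^2$, as $k\to\infty$
\begin{equation}
\label{scales}
a_{k+1}=a_k^{1+o(1)}\;,\qquad L_k=a_k^{1+o(1)}\;,\qquad C^k=a_k^{o(1)}\;.
\end{equation}

\subsection{Islands and clusters}
Given $V\subset\mc C_T$, let $V^0=V$ and
\[
V^{k+1}=\{z\in V^k\colon a_k<|z-z'|\le2L_k\text{ for some }z'\in V^k\}\;,\qquad V_k=V^k\setminus V^{k+1}\;.
\]
Two sites of $V_k$ are either within distance $a_k$ or farther apart than $2L_k$.

A \emph{$0$-cluster} with root $z$ is the set $\{z\}$. A \emph{$(k+1)$-cluster} with root $z$ is the union of two $k$-clusters with roots $z$ and $z'$, where $a_k<|z-z'|\le2L_k$. By induction, every $z\in V^k$ is the root of a $k$-cluster contained in $V$.

A $k$-cluster lies within distance $\sum_{j<k}2L_j\le a_k/8$ of its root. So the two halves of a $(k+1)$-cluster are at distance at least $a_k/2$. It follows that a $k$-cluster has $2^k$ sites. For each of its sites, the others split into groups, indexed by $j<k$, of $2^j$ sites at distance at least $a_j/2$ from it. The number $n_k$ of $k$-clusters with a given root satisfies $n_{k+1}\le(5L_k)^3n_k^2$. Since $\sum_j2^{-j}\log L_j<\infty$, this gives $n_k\le\rme^{C2^k}$.

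Fix $K$ with $2^K>|\mc C_T|$. Then $V^K=\emptyset$ for every $V$, and $L_K>T$.

\subsection{Paths avoiding a given set}
An \emph{input} is a family of vectors $\xi_{k,n}\in\{-a_k,\dots,a_k\}^2$, with $0\le k<K$ and $n\in\bb Z$. We call $(k,n)$ a \emph{node} of level $k$, located at time $nL_k$. Let $\xi_k(t)$ be the piecewise linear function with $\xi_k(nL_k)=\xi_{k,n}$. Given $V$ and an input, we define curves $\gamma_k\colon\bb Z\to\bb R^2$ by $\gamma_K=0$ and, for $k=K-1,\dots,0$,
\begin{align*}
\mc T_k&=\{s\in\bb Z\colon|\gamma_{k+1}(s)-y|\le2a_k\text{ for some }(y,s)\in V_k\}\;,\\
\gamma_k(t)&=\gamma_{k+1}(t)+\xi_k(t)+7a_k\Big(1-\frac{\dist(t,\mc T_k)}{L_k}\Big)_+(1,0)\;.
\end{align*}
We call the last term the \emph{detour}; it is zero if $\mc T_k=\emptyset$. Finally, $\pi(t)$ is the componentwise integer part of $\gamma_0(t)$.

The difference $\gamma_k-\gamma_{k+1}$ is bounded by $8a_k$, and its Lipschitz constant is at most $9a_k/L_k$. These constants sum to less than $1$. Hence $\pi$ and all the $\gamma_k$ are $1$-Lipschitz, and
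\begin{equation}
\label{close}
|\gamma_j-\gamma_k|\le9a_{k-1}\quad(j<k)\;,\qquad|\pi-\gamma_k|\le10a_{k-1}<a_k\;.
\end{equation}
The construction has three further properties.

\smallskip
\noindent(P1) \emph{The path $\pi$ does not visit $V$.} By Eq.\eqref{close}, it suffices to show that $|\gamma_k(s)-y|\ge a_k$ for all $(y,s)\in V_k$. If $\dist(s,\mc T_k)\ge L_k$, the detour vanishes and $|\gamma_{k+1}(s)-y|>2a_k$, which gives the claim. Otherwise there is $(y',s')\in V_k$ with $|s-s'|<L_k$ and $|\gamma_{k+1}(s')-y'|\le2a_k$. If the two sites are farther apart than $2L_k$, then $|y-y'|>2L_k$, while $|\gamma_k(s)-y'|\le L_k+10a_k$, and the claim follows. If they are within distance $a_k$, then $|\gamma_{k+1}(s)-y|\le4a_k$ and the detour at time $s$ exceeds $6a_k$. Since $|\xi_k|\le a_k$, the claim follows again.

\smallskip
\noindent(P2) \emph{Up to time $t$, the curve $\gamma_j$ depends only on the nodes $(k,n)$ with $k\ge j$ and $nL_k<t+2L_k$.} Indeed, the step of the recursion at level $k$ looks ahead by less than $L_k$, and $L_j+\dots+L_k<2L_k$.

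\smallskip
\noindent(P3) \emph{Let some nodes be independent and uniformly distributed, the others being fixed. For each $k<K$, let $S_k$ be a finite set of times at mutual distances at least $2L_k$. Assume that, for each $t\in S_k$, a node of level $k$ nearest to $t$ is random. Then, for any deterministic points $y(t)\in\bb R^2$,}
\begin{equation}
\label{anti}
\bb P\big(|\gamma_k(t)-y(t)|\le12a_{k-1}\text{ for all $k$ and }t\in S_k\big)\le\prod_k\Big(\frac{30a_{k-1}}{a_k}\Big)^{2|S_k|}\;.
\end{equation}
To see this, reveal the levels in decreasing order. The levels above $k$ determine $\gamma_{k+1}$ and the detour at level $k$. Condition also on the nodes of level $k$ other than the chosen nearest ones. Each $\gamma_k(t)$, $t\in S_k$, is then a constant plus a multiple, not smaller than $\frac12$, of its own nearest node. These nodes are distinct. For each of them, at most $(48a_{k-1}+1)^2$ of the $(2a_k+1)^2$ values are allowed. This proves Eq.\eqref{anti}.

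\subsection{Fans and disjoint channels}
Let $z=(y_0,t_0)\in\mc C_T$. Take any $V\subset\mc C_T$ and any input for which $\pi(t_0)=y_0$. Resample, independently and uniformly, the nodes with $nL_k\ge t_0+2L_k$. By (P2), the path still visits $z$. We call the resulting random path, restricted to $[t_0,T]$, a \emph{fan} from $z$. It depends on finitely many nodes. A resampled node is \emph{early} if $nL_k<t_0+M_k$, and \emph{late} otherwise.

\begin{lemma}
\label{lem:fan}
There is an absolute constant $C_0$ such that a fan, conditioned on any values of its early nodes, is a channel. Moreover, take two fans from sites at distance $D\ge1$, and sample their early nodes independently. Then the traces of the two channels intersect with probability at most $CD^{-1/4}$.
\end{lemma}

\begin{proof}
Fix the early nodes, a path $\pi'$, and times $t_0<t_1<\dots<t_m\le T$. For $i\ge1$, put $t_i$ in $S_k$ if $t_i-t_{i-1}\ge2M_k$. This can happen only for $k<K$. The times in $S_k$ are at least $2L_k$ apart, and their nearest nodes of level $k$ are late. By Eqs.\eqref{close} and \eqref{anti},
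\[
\bb P\big(\pi(t_i)=\pi'(t_i)\text{ for all }i\big)\le\prod_{i=1}^m\mathsf q(t_i-t_{i-1})\;,\qquad \mathsf q(s)=\prod_{k\colon 2M_k\le s}\Big(\frac{30a_{k-1}}{a_k}\Big)^2\;.
\]
If $2M_j\le s<2M_{j+1}$, then $\mathsf q(s)=30^{2j+2}a_j^{-2}=s^{-4/3+o(1)}$, by Eq.\eqref{scales}. Thus Eq.\eqref{channel} holds with $C_0=\sum_{s\ge1}\mathsf q(s)<\infty$.

Consider now two fans, with curves $\gamma_k,\gamma_k'$ and initial times $t_0\ge t_0'$. If the traces meet at time $t$, then $t-t_0'\ge D/2$, because paths are $1$-Lipschitz. Let $E_k$ be the event that they meet at a time $t\le T$ with
\[
M_{k-1}/2<t-t_0'\le M_k/2\;,
\]
where $M_{-1}=0$. Only the $k$ with $M_k\ge D$ contribute, so it suffices to prove that $\bb P(E_k)\le CM_k^{-1/4}$. We may assume that $k$ is large and that $M_{k-1}/2<T$. Let $J$ be the largest index with $3L_J\le M_{k-1}/2$. Then $k<J<K$, and $a_J=a_k^{3/2+o(1)}$.

By (P2), for $t$ in the above range, $\gamma_k(t)$ and $\gamma_k'(t)$ do not depend on the late nodes. By Eq.\eqref{close}, a meeting at time $t$ therefore implies $|\gamma_k(t)-\gamma'_k(t)|\le20a_{k-1}$, whatever the late nodes are. We now sample these nodes too. Let $\hat t$ be the first multiple of $a_k$ not smaller than $t$. Then $|\gamma_k(\hat t)-\gamma_k'(\hat t)|\le3a_k$, and by Eq.\eqref{close}
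\[
|\gamma_j'(\hat t)-\gamma_k(\hat t)|\le12a_{j-1}\qquad\text{for }k<j\le J\;.
\]
Since $\hat t-t_0'\ge3L_J$, the nodes of the second fan nearest to $\hat t$ at these levels are resampled. We condition on the first fan and apply Eq.\eqref{anti}. For a given $\hat t$, the displayed event has probability at most $30^{2J}(a_k/a_J)^2=a_k^{-1+o(1)}$. There are at most $M_k/a_k=a_k^{1/2+o(1)}$ values of $\hat t$. Hence $\bb P(E_k)\le a_k^{-1/2+o(1)}=M_k^{-1/3+o(1)}$.
\end{proof}

\subsection{Conclusion of the proof}
Fix a realization of $\mc B$. A site $z\in\mc B$ is \emph{visible} if there is a fan from $z$, built from some subset of $\mc C_T$, whose paths visit no site of $\mc B$ after $z$. From now on, $V$ is the set of visible sites.

\smallskip
\noindent\emph{Step 1: no path built from $V$ visits $\mc B$.} Suppose otherwise. Among the sites of $\mc B$ visited by such paths, choose one, $z$, with the largest time. Take an input whose path visits $z$, and form the corresponding fan. All its paths are built from $V$. By the choice of $z$, they avoid $\mc B$ at later times. Thus $z\in V$, which contradicts (P1).

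\smallskip
\noindent\emph{Step 2: if $0\in\mc B$, then for some $k$ the set $V^k$ contains a site with $|z|\le2L_k$.} Suppose that there is no such site, and take the zero input. We claim that $\gamma_k(t)=0$ for $|t|\le L_k$. This is true for $k=K$. If it holds for $k+1$, then $\mc T_k$ has no point in $[-2L_k,2L_k]$, so the detour vanishes for $|t|\le L_k$. The claim follows by induction. Hence $\pi(0)=0$, and $0\notin\mc B$ by Step 1.

\smallskip
\noindent\emph{Step 3: every $k$-cluster contained in $V$ has an exposed subset with at least $2^k/C_2$ sites, where $C_2$ is an absolute constant.} For each site of the cluster, choose a fan as in the definition of visibility. Sample the early nodes of all these fans independently. By Lemma \ref{lem:fan} we obtain channels, and their traces meet $\mc B$ only at their starting points. Join two sites if their traces intersect. By the same lemma, the expected degree of each site is at most
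\[
\sum_{j\ge0}2^j\,C\,(a_j/2)^{-1/4}=:C_2-1<\infty\;.
\]
So, for some values of the early nodes, the average degree is at most $C_2-1$. By Tur\'an's theorem, the graph then has an independent set with at least $2^k/C_2$ sites. This set is exposed.

\smallskip
By Steps 2 and 3, if $0\in\mc B$ then some $k$-cluster with root $|z|\le2L_k$ has an exposed subset with at least $2^k/C_2$ sites. We sum over $k$, the root, the cluster and the subset, and use Eq.\eqref{exposed}:
\[
\bb P(0\in\mc B)\le\sum_{k\ge0}(5L_k)^3\,\rme^{C2^k}\,2^{2^k}\,p^{2^k/C_2}\;.
\]
The right-hand side does not depend on $T$ and tends to zero as $p\to0$. \qed

\end{document}
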